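\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{parskip,amsthm,amsmath,amssymb,booktabs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\del}{\mathrm{del}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tw}{\widetilde{w}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\congest}{\textsf{CONGEST}}
\newcommand{\pram}{\textsf{PRAM}}
\newcommand{\rr}{\textcircled{r}}

\title{Deterministic Parallel Decompositions, Spanning Trees\\ and Embeddings with Optimal Logarithmic Loss}
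\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that polylogarithmically many approximate distance computations suffice to compute, deterministically, a strong-diameter decomposition of a weighted graph with the optimal loss $O(\log n)$. If the cluster centers must come from a set $Q$ of terminals, the loss is $O(\log |Q|)$. The previous deterministic bound, due to Rozho\v{n} \rr{} Elkin \rr{} Grunau \rr{} Haeupler, was $O(\log^3 n)$. The main tool is a local search that replaces random shifts. We also obtain optimal versions of both main applications of their work, again deterministically and with near-linear work and polylogarithmic depth:

-- A spanning tree with average stretch $O(\log n)$. Such trees were recently constructed in polynomial time by Hajiaghayi, who left a near-linear time construction open. The best stretch known in near-linear time was $O(\log n\log\log n)$, even for sequential randomized algorithms.

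-- An embedding into $O(\log^3 n)$-dimensional $\ell_1$ or $\ell_2$ space with distortion $O(\log n)$. This derandomizes Bourgain's embedding in near-linear time.
\end{abstract}

\section{Introduction}

A low-diameter decomposition splits a graph into clusters of radius $R$ while cutting only about $\alpha\sum_e \ell(e)/R$ edges, where $\ell(e)$ is the length of $e$. We call $\alpha$ the \emph{loss}. Sequential ball growing gives loss $O(\log n)$, and this is best possible.

Rozho\v{n} \rr{} Elkin \rr{} Grunau \rr{} Haeupler \cite{REGH} reduced the problem deterministically to approximate shortest paths, for which fast parallel and distributed algorithms exist \cite{RGHZL}. Their reduction has loss $O(\log^3 n)$, and further logarithmic factors appear in its applications. This paper removes all the extra factors.

\begin{center}
\begin{tabular}{lcc}
\toprule
 & \cite{REGH} & This paper (optimal)\\
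\midrule
Loss of a strong-diameter decomposition & $O(\log^3 n)$ & $O(\log n)$\\
Average stretch of a spanning tree & $O(\log^5 n)$ & $O(\log n)$\\
Distortion of an $\ell_1$-embedding & $O(\log^4 n)$ & $O(\log n)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Main Results}

Throughout, $G=(V,E)$ is a connected undirected graph with $n$ nodes and $m$ edges. Each edge has a positive integer length $\ell(e)$ and a nonnegative integer weight $\mu(e)$, both polynomially bounded. We call an algorithm \emph{efficient} if it is deterministic and runs with $\tO(m)$ work and $\tO(1)$ depth in \pram{}, and in $\tO(\sqrt n+\mathrm{HopDiam}(G))$ rounds in \congest{}. Here $\tO$ hides polylogarithmic factors in $n$.

\begin{theorem}[A corollary of Theorem~\ref{thm:general}]\label{thm:ldd}
Let $Q\subseteq V$ and $R>0$ satisfy $d(Q,v)\le R$ for all $v$, and let $1/\poly\log n\le\eps\le1$. An efficient algorithm partitions $V$ into clusters such that:
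\begin{enumerate}
\item Each cluster $C$ has a center $q\in Q\cap C$ with $d_{G[C]}(q,v)\le d(Q,v)+\eps R$ for all $v\in C$.
\item The edges between different clusters have total weight
\[
O\Big(\frac{\log(2|Q|)}{\eps R}\Big)\cdot\sum_{e\in E}\mu(e)\ell(e).
\]
\end{enumerate}
\end{theorem}

This is Theorem 1.1 of \cite{REGH} with $\log(2|Q|)$ in place of the factor $\log^3 n$ proved there. For constant $\eps$ the bound is tight. Take a constant-degree expander, $Q=V$, and $R$ a small multiple of $\log n$. Every cluster then has at most $n/2$ nodes, so a constant fraction of the edges is cut.

\paragraph{Low-Stretch Spanning Trees}
Inserting Theorem~\ref{thm:ldd} into the tree construction of \cite{REGH} would give stretch $O(\log^3 n)$. A new construction gives the optimal bound.

\begin{theorem}\label{thm:lsst}
An efficient algorithm computes a spanning tree $T$ of $G$ with
\[
\sum_{e=\{u,v\}\in E}\mu(e)\,d_T(u,v)=O(\log n)\cdot\sum_{e\in E}\mu(e)\ell(e).
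\]
\end{theorem}

Taking $\mu(e)$ proportional to $1/\ell(e)$, up to rounding, gives average stretch $O(\log n)$. This matches the lower bound of \cite{AKPW}. The theorem is new even as a sequential $\tO(m)$-time algorithm.

\paragraph{$\ell_p$ Embeddings}
Our last result matches Bourgain's bound \cite{Bou}, which is tight for $\ell_1$ and $\ell_2$ \cite{LLR}.

\begin{theorem}\label{thm:embed}
An efficient algorithm computes a map $V\to\mathbb R^{O(\log^3 n)}$ that has distortion $O(\log n)$ in the $\ell_p$ norm for every $p\ge1$.
\end{theorem}

We do not optimize the polylogarithmic factors in the running times. For Theorems~\ref{thm:ldd} and~\ref{thm:lsst} they are larger than in \cite{REGH}. We treat only the deterministic problems, in which $\mu$ is given, and do not sample a tree with small expected stretch on every edge.

\subsection{Previous Work and Barriers}

\paragraph{Low-Diameter Decompositions}
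Miller, Peng and Xu \cite{MPX} give each center a random shift and assign each node to the center at the least shifted distance. With randomness, loss $O(\log n)$ is also achievable from approximate distances \cite{BEL,RHMGZ,Dou}. In unweighted graphs, Ghaffari et al.\ \cite{GGHIR} derandomize the shifts and obtain clusters of strong diameter $O(\log n\log\log\log n)$, with a round complexity that grows with the radius. For weighted graphs we know of no deterministic improvement on \cite{REGH} with near-linear work and polylogarithmic depth. That algorithm separates the terminals one identifier bit at a time. It pays for every bit both in radius and in cut edges, and a recursion within each bit costs the third logarithm.

\paragraph{Spanning Trees}
Alon, Karp, Peleg and West \cite{AKPW} conjectured that stretch $O(\log n)$ is possible. The star decompositions of \cite{EEST} gave polylogarithmic stretch. This was improved in \cite{ABN} and then by Abraham and Neiman \cite{AN}, who obtain stretch $O(\log n\log\log n)$ in sequential time $O(m\log n\log\log n)$. Hajiaghayi \cite{Haj} recently proved the conjecture, for arbitrary rational inputs. His algorithm removes one cluster at a time, guided by the masses of balls in the remaining graph. It takes polynomial time, and he leaves near-linear time as a separate question.

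The known parallel constructions \cite{BEGL,REGH} and the recent near-linear time construction of \cite{Dork} have stretch bounds of $O(\log^3 n)$ or larger. If the tree need not be a subgraph, stretch $O(\log n)$ is due to \cite{FRT}, and a randomized parallel algorithm to \cite{KPR}.

\paragraph{Embeddings}
Bourgain's embedding runs in randomized near-linear time \cite{LLR}. It relies on random sets that hit one ball and miss another, for all pairs of nodes at once. A near-linear time derandomization cannot afford to list these balls.

\subsection{Our Techniques and Contributions}

\paragraph{Shifts by Local Search}
The average shifted distance to the nearest center is a concave function of the shifts. It bends where nodes are nearly tied between two centers. We add a convex penalty of small curvature and descend to a local minimum. There the concave part cannot bend much, so few nodes are tied. The hyperbolic cosine penalty goes back to Spencer \cite{Spe}, and the argument is similar in spirit to random-walk perturbation in online learning \cite{DLN}. The search directions come from an error-correcting code applied to the identifiers, a device used for embeddings in \cite{REGH}.

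\paragraph{Clustering with Optimal Loss}
Given these shifts, only a thin boundary layer is undecided. We resolve it with blurry ball growing \cite{BEL,REGH} and the clustering theorem of \cite{REGH}, used as black boxes. The layer is so thin that their loss becomes a negligible additive error in the distances.

\paragraph{Priorities and Certificates}
The spanning tree is built from repeated star-like decompositions \cite{EEST}. As in \cite{ABN}, the nodes at which clusters are attached get priority in later steps. The vertex measure whose entropy pays for cut edges, the charging of each edge at its own distance scale, and the geometric growth of the cutting rate all appear in \cite{Haj}. We add two ingredients. The first is a rule for passing priorities along the tree, which lets us cut off many clusters at once. The second is a short backtracking search that removes the need to compute masses of balls.

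\subsection{Roadmap}
Section~\ref{sec:prelim} lists the tools we cite. Section~\ref{sec:search} gives the local search and Section~\ref{sec:cluster} the clustering theorem. Section~\ref{sec:lsst} constructs spanning trees. Section~\ref{sec:embed} constructs embeddings and can be read directly after Section~\ref{sec:search}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic Notation}
Logarithms are binary. We assume that $n$ is large and ignore the rounding of $\log n$. Balls $B_H(v,r)$ are closed. For terminals $Q$ with delays $\del(q)\ge0$, let $d_{H,\del}(Q,v)=\min_{q\in Q}(\del(q)+d_H(q,v))$. In a rooted forest $F$, $d_F(v)$ is the distance from $v$ to its root. Delays and distance parameters will be polynomially bounded rationals with a common polynomially bounded denominator, so they can be scaled to integers.

A \emph{request} is a triple $(v,r,\mu)$ of a node, a radius and a weight. A partition of $H$ \emph{splits} the request if $B_H(v,r)$ meets two parts. The \emph{volume} of a set of requests is $\sum\mu r$. A node holds at most $\deg_G(v)+1$ requests. An edge $e=\{u,v\}$ of weight $\mu$ is represented by $(u,\ell(e),\mu)$, which is split whenever $e$ is cut.

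\paragraph{Computational Model}
We use the oracles of \cite[Definitions 2.1--2.3 and A.2]{REGH}.
\begin{itemize}
\item The \emph{distance oracle} takes a subgraph $H$, terminals $Q$ with delays, and a distance bound. It returns a forest rooted in $Q$ that covers the nodes within that bound and realizes $d_{H,\del}(Q,\cdot)$ up to a factor $1+\eps'$.
\item The \emph{aggregation oracles} compute global sums, and sums and minima over ancestors or descendants in a rooted forest.
\item The \emph{potential oracle} takes a nonempty $A\subseteq V$. It returns a $1$-Lipschitz function $\phi_A$ with $d(A,v)/(1+\eps')\le\phi_A(v)\le d(A,v)$.
\end{itemize}
By \cite{RGHZL}, a deterministic algorithm is efficient if it consists of $\poly\log n$ rounds of local communication and oracle calls with $\eps'=1/\poly\log n$; see \cite[Theorem 2.4 and Appendix A]{REGH}. All our algorithms have this form. We need two more results.

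\begin{lemma}[{\cite[Theorem 4.1]{REGH}}]\label{lem:blur}
Given $H\subseteq G$, $S\subseteq V(H)$, requests of volume $\Lambda$ and $y>0$, one can efficiently find $S^+\supseteq S$ such that $d_{H[S^+]}(S,v)\le y$ for all $v\in S^+$, and the requests split by $\{S^+,V(H)\setminus S^+\}$ have weight $O(\Lambda/y)$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 5.1]{REGH}}]\label{lem:crude}
Let $H\subseteq G$ have terminals $Q$ with $d_{H,\del}(Q,\cdot)\le R$ and requests of volume $\Lambda$. Let $y\ge R/\poly\log n$ be positive. One can efficiently partition $H$ so that the split requests have weight $O(\Lambda/y)$, and each cluster $C$ contains a terminal $q$ with
\[
\del(q)+d_{H[C]}(q,v)\le d_{H,\del}(Q,v)+O(y\log^3 n)\qquad\text{for all }v\in C.
\]
\end{lemma}

Lemma~\ref{lem:crude} is the cited theorem with distance parameter $y\log n$ and precision $\min(1,y/R)/\log^2n$. Both results are stated in \cite{REGH} for one request per node. To allow several, put each on its own leaf, attached by an edge of length zero.

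\paragraph{Sign Vectors}
Let the elements of a set $I$ have distinct $O(\log n)$-bit identifiers. Encode them with an explicit binary code of constant rate and relative distance $1/10$ \cite{MS}. The positions of the code give a family $\Sigma$ of $O(\log n)$ vectors $\chi\in\{-1,1\}^I$ such that
\begin{equation}\label{eq:code}
\text{for all } i\ne j,\text{ at least }|\Sigma|/10\text{ of the vectors have }\chi_i\ne\chi_j.
\end{equation}
Each $\chi_i$ can be computed from the identifier of $i$ alone.

\section{Shifts by Local Search}\label{sec:search}

Fix a step size $0<y\le1/2$. For $\Psi:\mathbb R^I\to\mathbb R$ write
\[
\partial_\chi\Psi(x)=2\Psi(x)-\Psi(x+y\chi)-\Psi(x-y\chi).
\]
This is nonnegative if $\Psi$ is concave. For a minimum of linear functions it can be of order $y$ at a tie. The next lemma finds a point near the origin at which it is only $O(y^2)$.

\begin{lemma}\label{lem:search}
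Let $\pi_i\ge1/\poly(n)$ for $i\in I$, with $\sum_i\pi_i\le1$. Let $\Psi$ be $1$-Lipschitz in the $\ell_\infty$ norm. One can find $x\in(y\mathbb Z)^I$ with
\[
|x_i|\le\log(4/\pi_i)\quad\text{for all }i\in I,\qquad\quad\partial_\chi\Psi(x)\le6y^2\quad\text{for all }\chi\in\Sigma,
\]
using $O(y^{-2}\log^2n)$ sums over $I$ and evaluations of $\Psi$. Each evaluation is at a point of $(y\mathbb Z)^I$ of $\ell_\infty$ norm $O(\log n)$ and may have additive error $y^2/16$.
\end{lemma}

\begin{proof}
Let $P(x)=\sum_i\pi_i(\cosh x_i-1)$ and $\Phi=\Psi+P$. Start at $x=0$. The possible moves lead to the points $x\pm y\chi$ for $\chi\in\Sigma$, and to the point $x^-$ obtained by moving every nonzero coordinate by $y$ towards zero. Estimate $\Phi$ within $y^2/8$ at $x$ and at all these points. Make a move whose estimated gain is at least $y^2/2$, and stop if there is none.

Each move lowers $\Phi$ by at least $y^2/4$. So every iterate has $P(x)\le\Psi(0)-\Psi(x)\le\|x\|_\infty$. Since $\pi_i\ge1/\poly(n)$, this forces $\|x\|_\infty=O(\log n)$. Hence $\Phi(x)\ge\Phi(0)-O(\log n)$, and there are $O(y^{-2}\log n)$ moves.

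At the final point no move lowers $\Phi$ by more than $y^2$. The function $\cosh u-1$ has logarithmic derivative at least $1$ for $u>0$, so $P(x^-)\le e^{-y}P(x)$. Also $\Psi(x^-)\le\Psi(x)+y$. Therefore $(1-e^{-y})P(x)\le y+y^2$, which gives $P(x)\le2$. Thus $\sum_i\pi_i\cosh x_i\le3$, and $|x_i|\le\ln(6/\pi_i)\le\log(4/\pi_i)$. Finally, the two moves $x\pm y\chi$ give $\partial_\chi\Phi(x)\le2y^2$, so
\[
\partial_\chi\Psi(x)\le2y^2+2(\cosh y-1)\sum_i\pi_i\cosh x_i\le6y^2.\qedhere
\]
\end{proof}

\section{Clustering with Optimal Loss}\label{sec:cluster}

Our general theorem produces an almost exact Voronoi partition for suitably shifted terminals. Terminals come in groups that share a shift. A group with a large \emph{prior} is guaranteed a small shift. Each group has an identifier and a prior known to its members, one of which represents it in sums.

\begin{theorem}\label{thm:general}
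The input consists of:
\begin{enumerate}
\item A subgraph $H\subseteq G$ with requests of volume $\Lambda$.
\item Disjoint groups $(Q_i)_{i\in I}$ of terminals with delays, such that $d_{H,\del}(\bigcup_iQ_i,\cdot)\le R$.
\item Priors $\pi_i\ge1/\poly(n)$ with $\sum_i\pi_i\le1$.
\item Parameters $0<\xi\le D$ with $(R+D)/\xi\le\poly\log n$.
\end{enumerate}
An efficient algorithm outputs shifts $s_i$ and a partition $(V_i)_{i\in I}$ of $V(H)$, with empty parts allowed, such that:
\begin{enumerate}
\item $0\le s_i\le2D\log(8/\pi_i)$.
\item Every $v\in V_i$ satisfies $s_i+d_{H[V_i],\del}(Q_i\cap V_i,v)\le\min_j\big(s_j+d_{H,\del}(Q_j,v)\big)+\xi$.
\item The split requests have weight $O(\Lambda/D)$.
\end{enumerate}
\end{theorem}

\subsection{Intuition and Proof Sketch}
Take $y\approx\xi/\log^3n$ and think of requests of tiny radius. After the local search, only an $O(y/D)$ fraction of the volume lies within $O(y)$ of a tie. The nodes far from a tie keep their nearest group. On the others we run Lemma~\ref{lem:crude}. It splits weight $O(y\Lambda/D)\cdot O(1/y)=O(\Lambda/D)$ and adds at most $\xi$ to distances. To handle all radii in one search, we smooth each request's minimum at the scale of its own radius.

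\subsection{Main Proof}
Assume $|I|\ge2$, as the other case is trivial. Rescale so that $D=1$, and let $y$ be a small constant times $\xi/\log^3n$. Requests with $r>1$ have weight at most $\Lambda$, so we discard them. For $x\in\mathbb R^I$ put
\[
s_i=x_i+\lceil\log(4/\pi_i)\rceil,\qquad g_i(v)=s_i+d_{H,\del}(Q_i,v),\qquad g(v)=\min_ig_i(v).
\]
The \emph{margin} of $v$ is the second smallest of the $g_i(v)$ minus the smallest; it may be infinite. For a request $(v,r,\mu)$ let $\hat r=\max(r,y)$. The request is \emph{critical} if the margin of $v$ is at most $4\hat r$.

\begin{claim}\label{cl:critical}
We can efficiently find shifts that satisfy Property 1 and $\sum_{\mathrm{critical}}\mu r/\hat r\le240\Lambda$.
\end{claim}

\begin{proof}
If $\Lambda=0$, take $x=0$. Otherwise define for each request, with the convention $0\cdot\infty=0$,
\[
\psi(x)=\min_{i\ne j,\ \beta\in[0,1]}\Big[(1-\beta)g_i(v)+\beta g_j(v)-8\hat r\beta(1-\beta)\Big].
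\]
This is concave and $1$-Lipschitz in $x$. If $v$ has margin $u$, the minimum is attained by the best group $i$, the second best group $j$, and $\beta=\max(0,8\hat r-u)/(16\hat r)$. Apply Lemma~\ref{lem:search} to $\Psi=\Lambda^{-1}\sum\mu r\psi$. Property 1 follows from the bound on $|x_i|$.

Consider a critical request, so that $\beta\in[1/4,1/2]$, and a vector $\chi$ with $\chi_i\ne\chi_j$. Since $\partial_\chi=\partial_{-\chi}$, assume $\chi_j=1$. Let $t=y/(8\hat r)\le1/8$. Using $\beta-t$ at $x+y\chi$ and $\beta+t$ at $x-y\chi$ gives
\[
\psi(x+y\chi)+\psi(x-y\chi)\le2\psi(x)+16\hat rt^2-4yt=2\psi(x)-\frac{y^2}{4\hat r}.
\]
In all other cases $\partial_\chi\psi\ge0$. Averaging over $\chi$ and using \eqref{eq:code}, we get
\[
\frac1{10\Lambda}\sum_{\mathrm{critical}}\mu r\,\frac{y^2}{4\hat r}\le6y^2,
\]
which is the claimed bound.

To evaluate $\Psi$, each node needs its two smallest values $g_i(v)$, truncated at $R+O(\log n)$, up to a small multiple of $y^2$. The smallest takes one distance oracle call, after adding a common $O(\log n)$ to make the delays nonnegative. For the second smallest, split the groups by one identifier bit, compute the minimum on each side, and keep the larger value. The result is at least the second smallest $g_i(v)$, with equality for a bit that separates the two best groups. So we take the minimum over the bits. Precision $1/\poly\log n$ suffices.
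\end{proof}

\paragraph{Building the Partition}
Fix these shifts and add them to the delays. Compute a forest $F$ rooted at terminals such that $\tg(v)$, defined as $d_F(v)$ plus the shifted delay of the root of $v$, is at most $g(v)+y/10$. The \emph{owner} of $v$ is the group of its root. A node of margin above $y/10$ is owned by its best group. Let $\bd(v)$ be the distance from $v$ to the nearest node with another owner.

\begin{enumerate}
\item Compute a set $W$ with $\{\bd>0.5y\}\subseteq W\subseteq\{\bd>0.4y\}$. This is one oracle call. Its terminals are the endpoints of edges between different owners, each delayed by the length of its shortest such edge.
\item Let $S$ consist of the nodes whose entire $F$-path to the root lies in $W$.
\item Call a critical request \emph{short} if $r\le y/10$. Apply Lemma~\ref{lem:blur} to $S$ and the short requests, with parameter $y/10$. Put each node of $S^+$ in the part of its owner.
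\item Let $H'=H-S^+$. Its terminals are the nodes that are roots of $F$ or have their $F$-parent in $S^+$, with delays $\tg$. Apply Lemma~\ref{lem:crude} with parameter $y$ to $H'$ and the short requests centered in it. Put each cluster in the part of the owner of its terminal.
\end{enumerate}

\begin{claim}
Property 2 holds.
\end{claim}

\begin{proof}
Let $g^*(v)$ be the left-hand side of Property 2. For $v\in S$, the $F$-path of $v$ stays in its part, so $g^*(v)\le\tg(v)\le g(v)+0.1y$. A node $v\in S^+$ is joined to some $u\in S$ by a path in $S^+$ of length at most $0.1y$. This path has a single owner because $\bd(u)>0.4y$. Hence $g^*(v)\le g(u)+0.2y\le g(v)+0.3y$.

Let $q$ be the terminal of a cluster from Step 4. If $q$ is a root of $F$, then $g^*(q)\le\tg(q)$. Otherwise its parent $p\in S^+$ has the same owner, and $g^*(q)\le g(p)+0.3y+\ell(p,q)\le\tg(q)+0.3y$. Following $F$ upwards from any $v\in V(H')$ shows that its delayed distance in $H'$ is at most $\tg(v)$. So Lemma~\ref{lem:crude} gives $g^*(v)\le\tg(v)+O(y\log^3n)\le g(v)+\xi$.
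\end{proof}

\begin{claim}
Property 3 holds.
\end{claim}

\begin{proof}
We first show that a node $v$ of margin above $2y$ lies in $S$. Let $i$ be its best group, and hence its owner. Let $u$ lie on the $F$-path of $v$, at distance $l$ from $v$ along $F$. Then $g_i(u)\le\tg(u)\le g_i(v)+0.1y-l$. For $j\ne i$ we have $g_j(u)\ge g_j(v)-l>g_i(v)+2y-l$. So $u$ has best group $i$ and margin above $1.9y$. Every node within $0.5y$ of $u$ then has best group $i$ and margin above $0.9y$, and is owned by $i$. Thus $u\in W$, and $v\in S$.

If a request is not critical, all nodes of its ball have the same best group and margin above $4\hat r-2r\ge2y$. They lie in $S$ with the same owner, so the request is not split.

By Claim~\ref{cl:critical}, the critical requests with $r>y/10$ have weight $O(\Lambda)$, and the short requests have volume $O(y\Lambda)$. So Step 3 separates the balls of short requests of weight $O(\Lambda)$. Every other short request has its ball inside $S^+$ or inside $H'$. In the first case it is not split, because $\bd>0.3y$ on $S^+$. In the second case its ball in $H'$ equals its ball in $H$, and Step 4 splits weight $O(\Lambda)$ in total.
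\end{proof}

This proves Theorem~\ref{thm:general}.

\paragraph{Many Instances at Once}
We will run the algorithm on many instances with common $D$ and $\xi$, each contained in the node set of its own tree of a given forest. Each instance performs its own local search and computes its sums along its tree. The distance computations and Steps 1--4 run on the disjoint union. Properties 1 and 2 then hold in each instance, and Property 3 holds for the totals.

\subsection{Proof of Theorem~\ref{thm:ldd}}
Use one request per edge, singleton groups, zero delays, $\pi_q=1/|Q|$, and $\xi=D=\eps R/(3\log(8|Q|))$. By Property 2, each nonempty part $C$ contains its terminal $q$, and
\[
d_{G[C]}(q,v)\le d(Q,v)+2D\log(8|Q|)+D\le d(Q,v)+\eps R.
\]
Property 3 is the bound on the cut edges.\qed

\section{Low-Stretch Spanning Trees}\label{sec:lsst}

\subsection{Intuition and Proof Sketch}
We refine a partition into rooted clusters in $O(\log n)$ steps. Each step cuts new clusters off the old ones and attaches each by one edge of the final tree. It reduces the average distance $R$ to the root by a constant factor. If it cuts edges at rate $1/D$, it adds about $R/D$ to the average stretch. There are two difficulties.

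First, a step lengthens paths to the root, and these detours could compound. We therefore give high priors to the nodes at which clusters are attached. A cluster attached at distance $z$ from the root is one of only $2^{O(\eps z/D)}$ clusters cut off at that scale. So the path from its attachment to the root suffers only small detours afterwards, and they are summable because $D$ decreases geometrically. This nearly exact path pays for the detour inside the cluster.

Second, $R/D$ must be constant on average. A step can take $R/D=O(a)$ if it is given a \emph{certificate}: a refinement with much smaller radius and at most $a$ bits of additional entropy. We look for one by running a few steps ahead at a higher rate. If the entropy rises little, the result is a certificate and we backtrack. Otherwise we keep those steps and charge them to the entropy, which never exceeds $\log n$.

\subsection{One Refinement Step}

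Set $\eta=1/200$, $b=4/\eta$, $\theta=1/(4b^2)$ and $\zeta=1/\log^2n$. Let $\eps$ be a sufficiently small constant and $\gamma=\eps/32$. Hidden constants in bounds on distances and labels do not depend on $\eps$. Let $M=\sum_e\mu(e)\ell(e)$, which we may assume is positive, and define a probability measure by
\[
\nu(v)=\frac1{2n}+\frac1{4M}\sum_{e\ni v}\mu(e)\ell(e).
\]
The entropy $\Ent(\cX)=\sum_{X\in\cX}\nu(X)\log(1/\nu(X))$ of a partition lies in $[0,\log n]$ and does not decrease under refinement.

\begin{definition}[State]
A \emph{state} is a partition $\cX$ of $V$ into connected clusters. Each cluster $X$ has a \emph{root}, a \emph{favorite} node, and \emph{priorities} $w(v)\ge0$ with $w(X)\le1$. The \emph{height} $h(v)$ is the distance in $G[X]$ from $v\in X$ to the root. The \emph{label} $\lambda(v)$ is $0$ if $v$ is a favorite, and $1+b\log(1/w(v))\in[1,\infty]$ otherwise. The state is \emph{$R$-bounded} if $\sum_v\nu(v)h(v)\le R$ and $\max_vh(v)\le R\log n$.
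\end{definition}

\begin{definition}[Certificate]
An \emph{$(R,a)$-certificate} for $\cX$ is a refinement $\cZ$ into connected parts, each with a center, such that $\Ent(\cZ)-\Ent(\cX)\le a$ and $\sum_v\nu(v)d_\cZ(v)\le\gamma R$. Here $d_\cZ(v)$ is the distance from $v$ to the center of its part, measured inside that part.
\end{definition}

A step partitions each cluster $X$ into new clusters. One of them, the \emph{core}, keeps the root of $X$. Every other new cluster $Y$ has a root $q_Y$ and a \emph{bridge} $\{q_Y,p_Y\}\in E$ to another new cluster in $X$. Following bridges always leads to the core.

The \emph{chain} of $v$ is the sequence $v_1=v,v_2,\dots$ with $v_{i+1}=p_Y$ for $v_i\in Y$. It ends in the core. We use primes for the new state and define
\[
h^+(v)=\sum_ih'(v_i)+(\text{total length of the bridges on the chain}),\qquad\lambda^+(v)=\sum_i\lambda'(v_i).
\]

\begin{lemma}\label{lem:step}
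Suppose we are given an $R$-bounded state, an $(R,a)$-certificate with $a\ge1$, and $D\le\gamma R/a$ with $R/D=O(\log n)$. We can efficiently perform a step with the following properties.
\begin{enumerate}
\item[(a)] Progress: the new state is $(1-\eta)R$-bounded.
\item[(b)] Cut: the newly cut edges $e=\{u,v\}$ satisfy $\sum\mu(e)(h(u)+h(v))=O(MR/D)$.
\item[(c)] Labels: $\lambda^+(v)\le(1+\eta/4)\lambda(v)$.
\item[(d)] Detours: if $\lambda(v)<\infty$, then $h^+(v)\le(1+\zeta)h(v)+O\big(\sqrt{h(v)D\lambda(v)}\big)$.
\item[(e)] Attachment: core nodes have $h'(v)\le(1+\zeta)h(v)$. For every other new cluster $Y$ there is $L>0$ such that $h'(v)\le h(v)-(1-O(\eps))L$ for all $v\in Y$, and
\[
\ell(q_Y,p_Y)+h^+(p_Y)\le(1+O(\eps))L,\qquad D\lambda^+(p_Y)=O(\eps L).
\]
\end{enumerate}
\end{lemma}

\paragraph{The Algorithm}
A \emph{scale} is a power of two $k\ge1$. With it we associate $\rho=kD$ and $z=\rho/\eps$, and we require $z\le R\log n$. There are $O(\log\log n)$ scales. Divide them into four classes according to $\log k\bmod4$. We run the procedure below once for each class, estimate $\sum_v\nu(v)h'(v)$ within a factor $1+\zeta$, and keep the outcome with the smallest estimate.

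All calls to Theorem~\ref{thm:general} use $\xi=D/\log^3n$. They have one request for each edge $e=\{u,v\}$ of their input graph, of weight $\mu(e)(\bar h(u)+\bar h(v))$. Here $\bar h$ is an integer estimate with $h\le\bar h\le2h$.

All clusters $X$ are processed in parallel. Let $x$ be the root of $X$. We maintain a current core $K$, a current favorite $f\in K$, and values $\tw$. Initially $K=X$, $f$ is the favorite of $X$, and $\tw=w$. For each scale $k$ of the class, in decreasing order, perform the following \emph{round}.

\begin{enumerate}
\item Compute a spanning tree $F$ of $G[K]$, rooted at $x$, with $d_F(v)\le d_{G[K]}(x,v)+\xi$.
\item If $2^k\ge n$, all nodes are \emph{targets}. Otherwise the targets are the centers of the certificate parts $Z\subseteq X$ with $\nu(Z)\ge2^{-k}\nu(X)$. Let $A$ be the set of targets $t\in K$ with $d_F(t)\ge z$. Note that $|A|\le2^k$. If $A$ is empty, end the round.
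\item Apply Theorem~\ref{thm:general} to $G[K]$, with $\rho$ in place of $D$ and two groups of prior $1/2$. The first is $\{x\}$, with delay $11\rho$. The second is $A$, with delays $d_F$. Call the resulting parts $K'$ and $U$.
\item The \emph{entry} $q(v)$ of $v\in U$ is its root in the forest $F[U]$. Call $v\in U$ \emph{important} if $v\in A$, or $v=f$, or $\tw(v)\ge2^{-k}$. Let $Q$ be the set of entries of important nodes. If $f\in U$, the entry $q(f)$ is \emph{favored}. Apply Theorem~\ref{thm:general} to $G[U]$ with parameter $D$ and singleton groups $q\in Q$. The delay of $q$ is $d_F(q)$ if it is favored, and $d_F(q)+10D$ otherwise. Its prior is
\[
\pi_q=\frac14\Big(\frac1{|Q|}+\mathbf 1[q\text{ is favored}]+\sum_{v\in U:\,q(v)=q}\tw(v)\Big).
\]
\item Each nonempty part $Y$ becomes a new cluster. Its root $q_Y$ is its terminal, and $p_Y\in K'$ is the $F$-parent of $q_Y$. Increase $\tw(p_Y)$ by $\tw(Y)+\theta4^{-k-1}$. If $f\in Y$, then $f$ is the favorite of $Y$, and $p_Y$ becomes the current favorite. Otherwise the favorite of $Y$ is a node of largest $\tw$. Set $K=K'$.
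\end{enumerate}

At the end $K$ is the core and $f$ is its favorite. In each new cluster $Y$, including the core, set $w'(v)=\tw(v)/\tw(Y)$, with $0/0=0$. The priorities in a cluster have a common denominator, whose length grows by $O(\log^2n)$ bits per step. So they can be stored exactly.

We always have $\tw(K)\le1+\theta\le2$. Indeed, while this holds, $|Q|\le2^k+1+2\cdot2^k\le4\cdot2^k$. The round then increases $\tw(K)$ by at most $\theta2^{-k}$, and these amounts sum to at most $\theta$. In particular, the priors in Step 4 sum to at most $1$.

By Property 2 of Theorem~\ref{thm:general}, distances from $x$ in $G[K']$ exceed those in $G[K]$ by at most $\xi$. So there is $\sigma=O(\xi\log\log n)$ such that in every round
\begin{equation}\label{eq:sigma}
h(v)\le d_F(v)\le h(v)+\sigma\quad\text{for }v\in K,
\end{equation}
and $h'(v)\le h(v)+\sigma$ in the final core. The next claim shows, among other things, that Steps 4 and 5 are well defined.

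\begin{claim}\label{cl:round}
In every round:
\begin{enumerate}
\item $U$ contains all $v\in K$ with $d_{G[K]}(A,v)\le\rho$.
\item Every $v\in U$ has some $t\in A\cap U$ with $d_F(t)+d_{G[U]}(t,v)\le d_F(v)+20\rho$. Moreover $h(v)\ge z/2$, so $x\notin U$.
\item For $v\in Y\subseteq U$, define the detour $\delta(v)=d_F(q_Y)+h'(v)-d_F(v)$. Then $\delta(v)\le O(\rho)$ and $\delta(v)\le O(D\log(4/\tw(v)))$. If $v$ is the current favorite, then $\delta(v)\le\xi$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $d_K$ for $d_{G[K]}$. The shifts in Step 3 lie in $[0,8\rho]$. For $v\in K'$ and $t\in A$, Property 2 gives
\[
11\rho+d_K(x,v)\le8\rho+d_F(t)+d_K(t,v)+\xi\le8\rho+d_K(x,v)+2d_K(t,v)+2\xi.
\]
Hence $d_K(t,v)>\rho$, which is the first item. For $v\in U$, Property 2 gives $t\in A\cap U$ with $d_F(t)+d_{G[U]}(t,v)\le19\rho+d_K(x,v)+\xi\le d_F(v)+20\rho$. Then $z\le d_F(t)\le h(v)+21\eps z$, which proves the second item.

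In Step 4, Property 2 gives for every $q\in Q$
\begin{equation}\label{eq:compare}
d_F(q_Y)+h'(v)\le d_F(q)+d_{G[U]}(q,v)+10D+2D\log(8/\pi_q)+\xi.
\end{equation}
Also $d_F(q(u))+d_{G[U]}(q(u),u)\le d_F(u)$ for all $u\in U$. Take $q=q(t)$ with $t$ from the second item. Since $\pi_q\ge2^{-k}/16$, we get $\delta(v)\le O(\rho)$. If $\tw(v)<2^{-k}$, this implies the second bound on $\delta(v)$. Otherwise $v$ is important, and we use \eqref{eq:compare} with $q=q(v)$ and $\pi_q\ge\tw(v)/4$.

For $v=f$, compare with $q(f)$ in Property 2. If $q_Y=q(f)$, the shifts cancel. Otherwise $q_Y$ has the extra delay $10D$, while the shift of $q(f)$ is at most $2D\log32=10D$. In both cases $\delta(f)\le\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The algorithm makes $O(\log\log n)$ calls to Theorem~\ref{thm:general}. In each, all delays and distances are at most $\xi\cdot\poly\log n$, and sums are taken along $F$. The remaining operations are oracle calls. So the algorithm is efficient.

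\textbf{Cut.} The requests of all edges have volume at most $8M\sum_v\nu(v)h(v)\le8MR$. Step 3 therefore cuts weight $O(MR/\rho)$, which sums to $O(MR/D)$ over the scales. The sets $U$ of different rounds are disjoint, so Step 4 cuts weight $O(MR/D)$ in all rounds together.

\textbf{Labels.} The chain of the old favorite consists of new favorites, so its $\lambda^+$ is $0$. Call the clusters on that chain \emph{marked}. Now let $v$ have final value $\tw(v)>0$, and let its chain be $v_i\in Y_i$. Since $\tw(v_{i+1})\ge\tw(Y_i)$, the following sum telescopes:
\[
\sum_i\log\frac1{w'(v_i)}=\sum_i\log\frac{\tw(Y_i)}{\tw(v_i)}\le\log\frac{1+\theta}{\tw(v)}.
\]
If $Y_i$ is unmarked and $v_i$ is not its favorite, then $w'(v_i)\le1/2$, so $v_i$ contributes at least $1$ to this sum. After the first marked cluster, the chain consists of favorites. So the number of non-favorites on the chain exceeds the sum by at most one, and
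\begin{equation}\label{eq:label}
\lambda^+(v)\le1+(b+1)\log\frac{1+\theta}{\tw(v)}.
\end{equation}
Property (c) follows from $\tw(v)\ge w(v)$ and $(b+1)\log(1+\theta)\le1/b=\eta/4$.

\textbf{Detours.} Suppose $v_i$ leaves the core in the cluster $Y$. By \eqref{eq:sigma},
\[
h'(v_i)+\ell(q_Y,p_Y)+h(v_{i+1})\le h'(v_i)+d_F(q_Y)\le h(v_i)+\delta(v_i)+\sigma.
\]
The nodes of a chain leave the core at strictly decreasing scales. Summing over them gives
\begin{equation}\label{eq:chain}
h^+(v)\le h(v)+\sum_i\delta(v_i)+O(\sigma\log\log n),
\end{equation}
and the last term is at most $\zeta D/2$.

Only nodes of height at least $z/2\ge D$ leave the core. So if $h(v)<D$, a whole shortest path from $x$ to $v$ stays in the core, and $h^+(v)=h'(v)=h(v)$. Assume $h(v)\ge D$. If $v$ is the old favorite, each $\delta(v_i)$ is at most $\xi$, and $h^+(v)\le(1+\zeta)h(v)$. Otherwise $\tw(v_i)\ge w(v)$, so Claim~\ref{cl:round} gives
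\[
\delta(v_i)\le O\big(\min(\rho_i,D\lambda(v))\big)\le O\big(\sqrt{\rho_iD\lambda(v)}\big),
\]
where $\rho_i$ belongs to the round in which $v_i$ leaves. The $\rho_i$ decrease geometrically and $\rho_1\le h(v)$. This proves (d).

\textbf{Attachment.} The bound for core nodes follows from the preceding argument, as their chains have no detours. For a cluster $Y$ cut off at scale $k$, let $L=d_F(q_Y)$. Then $L\ge z/2$, so $\rho\le2\eps L$. Claim~\ref{cl:round} gives $h'(v)\le h(v)-L+O(\rho)$ on $Y$. The chain of $p_Y$ involves only smaller scales, so \eqref{eq:chain} gives $\ell(q_Y,p_Y)+h^+(p_Y)\le L+O(\rho)$. Finally $\tw(p_Y)\ge\theta4^{-k-1}$, so \eqref{eq:label} gives $D\lambda^+(p_Y)=O(Dk)=O(\rho)$.

\textbf{Progress.} By (e), every node has $h'(v)\le(1+\zeta)h(v)$. Moreover, a node that leaves the core in the round with parameter $z$, or earlier, has $h'(v)\le h(v)-z/4$.

For the maximum height, let $h(v)\ge(R\log n)/2$. Every class has a scale with $h(v)/16<z\le h(v)$. This scale has $k=\eps z/D\ge\log n$, because $D\le\eps R/32$. So $v$ is a target, and it leaves the core by that round. Thus $h'(v)\le\frac{63}{64}h(v)$. It follows that $\max h'\le(1-\eta)R\log n$ for every class.

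For the average height, let $\tau(v)=\log(\nu(X)/\nu(Z))$, where $v\in Z\subseteq X$ and $Z\in\cZ$. Then $\sum_v\nu(v)\tau(v)\le a$. Call $v$ \emph{eligible} if
\[
h(v)\ge\frac4\eps\big(D+D\tau(v)+d_\cZ(v)\big).
\]
The other nodes contribute at most $12\gamma R/\eps\le R/2$ to $\bar R=\sum_v\nu(v)h(v)$.

For eligible $v$, take the scale with $h(v)/4<z\le h(v)/2$ and consider the run with its class. We have $k\ge\tau(v)$, so the center $t$ of the part of $v$ is a target. We also have $\rho\ge d_\cZ(v)$. Hence there is a path from $v$ to $t$ of length at most $\rho$, and all its heights lie in $[z,5z]$. Earlier rounds of this class have parameter at least $16z$, so they removed only nodes of height at least $8z$. Therefore the path is still in $K$, and $t\in A$. By Claim~\ref{cl:round}, $v$ leaves the core, so $h'(v)\le\frac{15}{16}h(v)$. The best of the four classes thus has
\[
\sum_v\nu(v)h'(v)\le(1+\zeta)\bar R-\frac{\bar R-R/2}{64}\le\Big(1+\zeta-\frac1{128}\Big)R.
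\]
This remains below $(1-\eta)R$ after the factor $1+\zeta$ lost in the estimate.
\end{proof}

\subsection{Distances in the Final Tree}

Consider states $\cX_0=\{V\},\cX_1,\dots,\cX_J$, where $J=O(\log n)$ and $\cX_J$ consists of singletons. Suppose that $\cX_{j+1}$ arises from $\cX_j$ by Lemma~\ref{lem:step} with parameters $R_j,D_j$, and that
\begin{equation}\label{eq:decay}
D_{j+1}\le(1-\eta/2)D_j.
\end{equation}
We set $D_J=0$. The bridges of all steps form a spanning tree $T$, in which every cluster of every state induces a subtree. Let $h_j$ and $\lambda_j$ be the heights and labels in $\cX_j$. Let $\dep_j(v)$ be the distance in $T$ from $v$ to the root of its cluster in $\cX_j$.

\begin{lemma}\label{lem:depth}
For all $j$ and $v$ we have $\dep_j(v)\le4h_j(v)$. Consequently,
\[
\sum_{e=\{u,v\}}\mu(e)d_T(u,v)=O(M)\cdot\sum_{j<J}R_j/D_j.
\]
\end{lemma}

\begin{proof}
Let $\alpha_j=(1+\zeta)^{J-j}$, which is at most $1.1$. By (d), there is a constant $C_1$ such that $\sqrt{h^+}\le(1+\zeta)\sqrt h+C_1\sqrt{D\lambda}$ in every step. Put $C_2=8C_1/\eta$; it does not depend on $\eps$. We prove by downward induction on $j$ that
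\begin{align}
\sqrt{\dep_j(v)}&\le\alpha_j\Big(\sqrt{h_j(v)}+C_2\sqrt{D_j\lambda_j(v)}\Big)\quad\text{if }\lambda_j(v)<\infty,\label{eq:G1}\\
\dep_j(v)&\le3\alpha_jh_j(v).\label{eq:G2}
\end{align}
Both are trivial for $j=J$.

For $j<J$, $\dep_j(v)$ is the sum of $\dep_{j+1}(v_i)$ over the chain of $v$, plus the lengths of its bridges. Suppose $\lambda^+(v)<\infty$. Apply \eqref{eq:G1} to each $v_i$ and use the Euclidean triangle inequality. For every $l\ge0$ this gives
\begin{equation}\label{eq:mink}
\sqrt{l+\dep_j(v)}\le\alpha_{j+1}\Big(\sqrt{l+h^+(v)}+C_2\sqrt{D_{j+1}\lambda^+(v)}\Big).
\end{equation}
By (c) and \eqref{eq:decay}, $D_{j+1}\lambda^+(v)\le(1-\eta/4)D_j\lambda_j(v)$. Since $C_1+C_2\sqrt{1-\eta/4}\le C_2$, the case $l=0$ proves \eqref{eq:G1}.

For a core node, \eqref{eq:G2} follows from (e) and induction. Otherwise let $v\in Y$ and take $L$ from (e). Apply \eqref{eq:mink} to $p_Y$ with $l=\ell(q_Y,p_Y)$. For small enough $\eps$,
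\[
\dep_j(q_Y)\le1.1^2\Big(\sqrt{1+O(\eps)}+C_2\sqrt{O(\eps)}\Big)^2L\le2L,
\]
and also $h_{j+1}(v)\le h_j(v)-2L/3$. Hence
\[
\dep_j(v)=\dep_j(q_Y)+\dep_{j+1}(v)\le2L+3\alpha_{j+1}\big(h_j(v)-2L/3\big)\le3\alpha_jh_j(v).
\]

Finally, an edge $\{u,v\}$ cut in step $j$ has $d_T(u,v)\le\dep_j(u)+\dep_j(v)\le4(h_j(u)+h_j(v))$. Summing with (b) gives the second statement.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsst}}

It remains to supply certificates such that $\sum_jR_j/D_j=O(\log n)$. Start from the cluster $V$ with an arbitrary root and favorite, and zero priorities. Let $R_0=n\max_e\ell(e)$ and $R_j=(1-\eta)^jR_0$. Each state remembers its index $j$ and the last parameter $D_{j-1}$, where $D_{-1}=\infty$. Given an $(R_j,a_j)$-certificate $\cZ$, the procedure $\textsc{Step}(\cX,\cZ,a_j)$ applies Lemma~\ref{lem:step} with
\[
D_j=\min\big((1-\eta/2)D_{j-1},\ \gamma R_j/a_j\big).
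\]
We call $a_j$ the \emph{price} of the step. This choice ensures \eqref{eq:decay} and
\[
R_j/D_j\le(1-\eta/2)R_{j-1}/D_{j-1}+a_j/\gamma.
\]
Hence $\sum_jR_j/D_j=O(\sum_ja_j)$. All prices will be $O(\log n)$, so also $R_j/D_j=O(\log n)$, as Lemma~\ref{lem:step} requires.

Fix an integer constant $c\ge2$ with $(1-\eta)^c\le\gamma$. The algorithm runs in \emph{phases}, each using the following recursive procedure.

\textbf{Procedure} $\textsc{Certify}(\cX,a)$
\begin{enumerate}
\item If $a\ge\log n$, return the partition into singletons.
\item Set $\cY_0=\cX$. For $i=1,\dots,c$, compute $\cZ=\textsc{Certify}(\cY_{i-1},ca)$ and then $\cY_i=\textsc{Step}(\cY_{i-1},\cZ,ca)$.
\item Estimate $\Ent(\cY_c)-\Ent(\cX)$ within $1/4$. If the estimate is at most $3a/4$, return $\cY_c$, with its roots as centers.
\item Otherwise abandon all active calls and end the phase, with $\cY_c$ as the new current state.
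\end{enumerate}

If a call on a state of index $j$ returns, its output is an $(R_j,a)$-certificate. In Line 1 this is clear. In Line 3, the state $\cY_c$ is $\gamma R_j$-bounded, and its additional entropy is at most $3a/4+1/4\le a$. By induction, every call to \textsc{Step} is therefore valid.

A phase calls $\textsc{Certify}(\cX,1)$ on the current state. If this call returns, its state $\cY_c$ becomes the new current state. However the phase ends, we \emph{keep} the steps that lead from the old current state to the new one, and forget all others.

\begin{claim}
The steps kept in a phase have total price $O(1+\Gamma)$, where $\Gamma$ is the increase in entropy during the phase.
\end{claim}

\begin{proof}
If the top call returns, we keep $c$ steps of price $c$. Otherwise the phase ends in Line 4 of a call with some parameter $a$. The active calls have parameters $1,c,c^2,\dots,a$. The one with parameter $a'$ contributes at most $c$ kept steps, each of price $ca'$. So the total price is at most $2c^2a$. The last $c$ kept steps raise the entropy by at least $3a/4-1/4\ge a/2$, and no step lowers it.
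\end{proof}

The recursion has branching $c$ and depth at most $\log_c\log n+1$. So a phase tries $O(\log n)$ steps, and it keeps between $c$ and $O(\log\log n)$ of them. We stop after the first phase that ends with $R_j\log n<1$. Then all heights are zero, so all clusters are singletons. There are $O(\log n)$ phases and $J=O(\log n)$ kept steps. In total we invoke Lemma~\ref{lem:step} $O(\log^2n)$ times, so the algorithm is efficient.

The entropy rises by at most $\log n$ overall. By the claim, $\sum_ja_j=O(\log n)$. Lemma~\ref{lem:depth} now gives the theorem.\qed

\section{Deterministic $\ell_p$ Embedding}\label{sec:embed}

\subsection{Intuition and Proof Sketch}
As in \cite{Bou,LLR}, each coordinate is the distance to a set, and we need sets that hit one of two disjoint balls and miss the other. Give each node one of $O(\log n)$ levels. If both balls have a unique node of lowest level, then a level threshold and a sign vector define such a set. So it suffices to avoid ties, which is what Lemma~\ref{lem:search} does on average. Multiplicative weights turn this into a guarantee for every node and distance scale.

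\subsection{Proof of Theorem~\ref{thm:embed}}
Let $I=V$, $\pi_q=1/n$ and $y=1/320$, and use oracle precision $\eps'=1/\log^2n$. Let $\Delta$ range over the powers of two between $1/4$ and $n\max_e\ell(e)$. There are $N=O(n\log n)$ pairs $(v,\Delta)$. A ball is \emph{tied} under $x\in\mathbb R^V$ if the minimum of $x$ on it is attained more than once.

\begin{claim}\label{cl:ties}
We can efficiently find $x^1,\dots,x^J\in(y\mathbb Z)^V$, with $J=O(\log n)$ and $\|x^i\|_\infty\le\log(4n)$, such that the following holds for every $(v,\Delta)$. For uniformly random $i\in[J]$ and $t\in[\Delta,2\Delta)$, the ball $B(v,t)$ is tied under $x^i$ with probability at most $1/4$.
\end{claim}

\begin{proof}
Define
\[
\psi_{v,\Delta}(x)=\frac1\Delta\int_\Delta^{2\Delta}\min_{q\in B(v,t)}x_q\,dt,\qquad
\mathrm{cost}_{v,\Delta}(x)=\frac1{2y|\Sigma|}\sum_{\chi\in\Sigma}\partial_\chi\psi_{v,\Delta}(x).
\]
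The integrand is concave and $1$-Lipschitz in $x$, so the cost lies in $[0,1]$. If $\chi$ separates two minimizers in $B(v,t)$, the minimum drops by $y$ at both $x+y\chi$ and $x-y\chi$. By \eqref{eq:code}, the fraction of tied radii in $[\Delta,2\Delta)$ is therefore at most $10\,\mathrm{cost}_{v,\Delta}(x)$.

All these functions can be evaluated together. Let $x\in(y\mathbb Z)^V$ have norm at most an integer $L=O(\log n)$. For $j\in y\mathbb Z\cap[-L,L)$ let $A_j=\{q:x_q\le j\}$. Then
\[
\min_{q\in B(v,t)}x_q=L-y\cdot|\{j:d(A_j,v)\le t\}|.
\]
Multiplying $d(A_j,v)$ by at most $1+\eps'$ affects at most a $2\eps'$ fraction of the radii in $[\Delta,2\Delta)$. So $O(\log n)$ oracle calls give every $\psi_{v,\Delta}(x)$ within $O(1/\log n)$.

Give each pair weight $1$, and repeat the following $J=\lceil(\log N)/y\rceil$ times. Apply Lemma~\ref{lem:search} to the weighted average of the $\psi_{v,\Delta}$, obtaining $x^i$. The weighted average cost is then at most $3y$. Estimate each cost within $y$ by a number $u\in[0,1]$, and multiply the weight of the pair by $1+u\ge2^u$.

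The final total weight is at most $N(1+4y)^J\le2^{7yJ}$. So the estimates of each pair sum to at most $7yJ$, and its costs sum to at most $8yJ$. The probability of a tie is at most $80y=1/4$.
\end{proof}

The embedding has one coordinate for each $i\in[J]$, each $j\in y\mathbb Z$ with $|j|\le\log(4n)$, each $\chi\in\Sigma$ and each $s\in\{-1,1\}$. This coordinate is the potential $\phi_A$ of
\[
A=\{q:x^i_q\le j,\ \chi_q=s\},
\]
or zero if $A$ is empty. The dimension is $k=O(J|\Sigma|\log n)=O(\log^3n)$.

Fix $u\ne v$, let $d=d(u,v)$, and choose $\Delta\in(d/8,d/4]$. For $t\in[\Delta,2\Delta)$ the balls $B(u,t)$ and $B(v,t)$ are disjoint. By Claim~\ref{cl:ties}, for at least half of the pairs $(i,t)$ they have unique minimizers $q_u$ and $q_v$. Say $x^i_{q_u}\le x^i_{q_v}$. For each $\chi$ that separates $q_u$ and $q_v$, the set $A$ with $j=x^i_{q_u}$ and $s=\chi_{q_u}$ meets $B(u,t)$ and misses $B(v,t)$. So $t$ lies between $d(A,u)$ and $d(A,v)$. Integrating over $t$ and summing over the coordinates gives
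\[
\sum_A\big|\min(d(A,u),d)-\min(d(A,v),d)\big|\ge\frac{J\Delta}2\cdot\frac{|\Sigma|}{10}=\Omega\Big(\frac{kd}{\log n}\Big).
\]
Replacing $d(A,\cdot)$ by $\phi_A$ changes each term by at most $2\eps'd$. Removing the truncation at $d$ does not decrease any term. Hence the mean of $|\phi_A(u)-\phi_A(v)|$ over the coordinates is $\Omega(d/\log n)$. Its maximum is at most $d$, because each $\phi_A$ is $1$-Lipschitz. For every $p\ge1$, the $\ell_p$ distance divided by $k^{1/p}$ lies between this mean and this maximum. The distortion is therefore $O(\log n)$.\qed

\end{document}
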